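\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defns}[thm]{Definitions}

\newcommand{\g}{\mathfrak g}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\dep}{\operatorname{dp}}

\title[Near spectral gap for generic dense subgroups]
{Near spectral gap for generic dense subgroups of compact simple Lie groups, applications to random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a compact connected simple Lie group and $k\ge2$. For almost every $k$-tuple in $G$, we show that the gap of the associated Markov operator in an irreducible representation of large dimension $N$ is at least $\exp(-C\sqrt{\log\log N})$. This exceeds every negative power of $\log N$. The estimate holds almost everywhere in any analytic family of dense subgroups depending on at least two parameters modulo conjugation. It applies to rotations about two fixed axes, to local quantum gates and to surface groups, and gives equidistribution at an almost exponential rate.
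\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $G$ be a compact connected Lie group whose Lie algebra $\g$ is simple, of dimension $d$, and let $m$ be its Haar probability measure. A tuple $X=(X_1,\dots,X_k)\in G^k$ defines a random walk on $G$, with law and Markov operator
$$\mu_X=\frac12\delta_e+\frac1{4k}\sum_{i=1}^k(\delta_{X_i}+\delta_{X_i^{-1}}),\qquad P\varphi(x)=\int\varphi(gx)\,d\mu_X(g).$$
We call $X$ {\it dense} if it generates a dense subgroup. This amounts to $\|\pi(\mu_X)\|<1$ for every non trivial irreducible representation $\pi$ of $G$. The spectral gap property (SG) asks for a bound which is uniform in $\pi$.

Property (SG) is the hypothesis from which Conze and Guivarc'h \cite{CG} derive their limit theorems, and one of their questions is what remains when density alone is assumed. It holds for dense tuples with algebraic entries, by Bourgain and Gamburd \cite{BG08,BG12} and Benoist and de Saxc\'e \cite{BS}. For $G=SU(2)$, Gamburd, Jakobson and Sarnak \cite{GJS} conjectured that it holds for almost every tuple. A zero-one law is known in that case (\cite{Fi}, \cite{PS}), but the Diophantine estimate available for almost every tuple \cite{KR} is too weak for the method of \cite{BG08}. For general dense tuples, Varj\'u \cite{Va}, improving on Dolgopyat \cite{Do}, obtained
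$$1-\|\pi(\mu_X)\|\ge c\,(\log\dim\pi)^{-A},$$
with a fixed exponent $A$; the value $A=2$ is always admissible.

We show that, for almost every tuple, $A$ can be taken arbitrarily small. We do not prove (SG) itself. On the other hand, very little randomness is needed: two parameters suffice, whatever the dimension of $G$, and the subgroups need not be free.

\begin{defns}
An {\it analytic family} is a real analytic map $t\mapsto X(t)$ from a connected analytic manifold to $G^k$. It is {\it non degenerate} if, at some point $t$, the tuple $X(t)$ is dense and the image of the differential has dimension at least $2$ modulo the tangent space to the conjugation orbit of $X(t)$.
\end{defns}

The principle of the proof is the following. A small gap produces a thin almost invariant set $F\subset G$. We construct random words which are equidistributed at a very small scale, and yet keep a point of $F$ inside $F$ with a probability which is not too small. Commutators give access to small scales, but they normally lose a power in the word length at each change of scale. To avoid this loss, we record the Taylor coefficients of a word with respect to the parameters, together with its value. With two parameters these coefficients carry so much information that the length of the commutators becomes negligible.

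The theorem is stated in Section \ref{s1}, along with four lemmas. Section \ref{s2} shows how to form commutators without leaving $F$. The induction on scales occupies Section \ref{s3}. Applications, examples and questions follow.

\section{The spectral gap in analytic families}\label{s1}

\begin{thm}\label{main}
There is a constant $C$, depending only on $G$, with the following property. In any non degenerate analytic family, for almost every $t$ there is $c(t)>0$ such that every non trivial irreducible unitary representation $\pi$ of $G$ satisfies
$$\|\pi(\mu_{X(t)})\|\le1-c(t)\exp\Big(-C\sqrt{\log\log(3\dim\pi)}\Big).$$
In particular, for each $k\ge2$, this estimate holds for Haar almost every $X\in G^k$.
\end{thm}

{\bf Notations.} The letters $c,C$ denote positive constants depending only on $G$. The constant $C_*$ and those implied by $O(\cdot)$ may also depend on the family and on the point considered. We identify $\g$ with ${\rm ad}\,\g\subset\End(\g)$, put $\bar G=\Ad G$, and use the operator norm $\|\cdot\|$ of an invariant inner product. Recall that $\g$ is absolutely irreducible under $\bar G$, and that $-1\notin\bar G$. For a word $w$ in $k$ letters and their inverses, $w(t)$ denotes $\Ad w(X(t))$.

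\medskip{\it Reduction to two parameters}

At a dense point, the matrices $w(t)$ span $\End(\g)$ (Burnside) and one of them has infinite order (Schur). These two properties imply density. Like the condition on the differential, they persist outside a countable union of proper analytic subsets.

By localization and Fubini's theorem, we may therefore suppose that $t$ ranges over $[-1,1]^2$, that $\Ad X_i(t)^{\pm1}$ is bounded and holomorphic on the polydisc of radius $4$, and that almost every $t^0$ satisfies:

\smallskip
$(*)$ $X(t^0)$ is dense, and the $\g$-valued cocycles $c_i(w)=\partial_iw(t^0)\,w(t^0)^{-1}$, $i=1,2$, are linearly independent modulo coboundaries.
\smallskip

Write $\bar w=w(t^0)$, and let $w_\alpha$, $\alpha\in\mathbb N^2$, be the Taylor coefficients of $w(t)$ at $t^0$. Apart from $(*)$, genericity is used only through the next lemma.

\begin{lem}\label{dio}
For almost every $t^0$ there is $C_*$ such that, for every large integer $\ell$, every word $w$ of length at most $2\ell$ and every $\alpha\ne0$,
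$$\|w_\alpha\|\le e^{C_*\ell|\alpha|}\big(\|\bar w-1\|+e^{-\ell^{200}}\big).$$
\end{lem}
\begin{proof}
An entry of $w(t)-1$ is bounded by $e^{O(\ell)}$ on the polydisc of radius $4$. Its Taylor polynomial $f$ at the origin, of degree $N=\ell^{201}$, approximates it within $e^{-\ell^{200}}$ on the polydisc of radius $2$. By Cauchy's inequalities the same bound holds for the differences of Taylor coefficients at $t^0$.

If $q$ is a polynomial of degree at most $N$ in one variable, $|q'|>\lambda|q|$ can hold only within distance $N/\lambda$ of a root. Hence the set where $|\partial_i\partial^\alpha f|>\lambda|\partial^\alpha f|$, for some $i$ and $\alpha$, has measure $O(N^4/\lambda)$. Outside it, $|\partial^\alpha f|\le\lambda^{|\alpha|}|f|$ for all $\alpha$. There are $e^{O(\ell)}$ polynomials $f$. Take $\lambda=e^{C_*\ell/2}$ with $C_*$ large and apply the Borel--Cantelli lemma.
\end{proof}

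We fix a point $t^0$ satisfying $(*)$ and Lemma \ref{dio}, and translate it to $0$. For $x\in G$, we write $wx$ for $w(X(0))\,x$.

\medskip{\it Preliminary lemmas}

\begin{lem}\label{sk}
The first jets $(c_1(w),c_2(w),\bar w)$ are dense in $\mathcal G=\g^2\rtimes\bar G$. For $\zeta<1/2$, every element of a given compact subset of $\mathcal G$ is within $\zeta$ of the first jet of a word of length $O(\log^C(1/\zeta))$.
\end{lem}
\begin{proof}
Let $\mathcal H$ be the closure of the group of first jets. The projection of its Lie algebra to the Lie algebra of $\bar G$ is an ideal. If it were zero, the identity component of $\mathcal H$ would be abelian. By Auslander's theorem (\cite{Ra}, Theorem 8.24), the closure of the projection of $\mathcal H$ to $\bar G$ would then have a solvable identity component, which is false. Thus $\mathcal H$ projects onto $\bar G$.

The closed subgroup $W=\mathcal H\cap\g^2$ is $\bar G$-invariant. It is a subspace, since $\bar G$ is connected and fixes no non zero vector in any quotient module of $\g^2$. If $W\ne\g^2$, it is annihilated by a non zero map $(v_1,v_2)\mapsto a_1v_1+a_2v_2$. The compact group $\mathcal H/W$ then acts affinely on $\g$ and has a fixed point. So $a_1c_1+a_2c_2$ is a coboundary, contrary to $(*)$.

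The second assertion is the Solovay--Kitaev theorem for the perfect group $\mathcal G$ (\cite{DN}, \cite{Ku}). Indeed, an element within $\zeta$ of the identity is, up to $O(\zeta^{3/2})$, a product of $\dim\mathcal G$ commutators of elements of size $O(\zeta^{1/2})$, and it is enough to know these within $\zeta$. The precision thus passes from $\zeta$ to $O(\zeta^{3/2})$ when the length is multiplied by $C$.
\end{proof}

Let $\mathcal K$ be the closure of $\{(g-1)/\|g-1\|:g\in\bar G,\ g\ne1\}$. The added points are unit vectors of $\g$.

\begin{lem}\label{haar}
There is an integer $r=r(G)$ such that, if $\sigma_1,\dots,\sigma_r$ are independent and Haar distributed in $\bar G$ and $0<\zeta<1$, the following holds.

a) For $U,V\in\mathcal K$, we have $\|[V,\sigma_1^{-1}U\sigma_1]\|\ge\zeta$ with probability at least $1-C\zeta^c$.

b) For $U_1,\dots,U_r\in\mathcal K$, with probability at least $1-C\zeta^c$, every $E\in\End(\g)$ of trace zero satisfies $\sum_j\|[E,\sigma_j^{-1}U_j\sigma_j]\|\ge\zeta\|E\|$.

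c) For $\xi_1,\dots,\xi_r\in\g$ of norm at least $\zeta$, the vector $\sum_j\sigma_j\xi_j\sigma_j^{-1}$ has a density bounded by $C\zeta^{-d}$.
\end{lem}
\begin{proof}
In a finite dimensional space of analytic functions on a compact connected manifold, the functions of norm $1$ have at each point a derivative of bounded order which is bounded below. Van der Corput's estimates (\cite{St}, Chapter VIII) give uniform power bounds for their sublevel sets and, if the space contains no non zero constant, for the oscillatory integrals having them as phases.

A matrix which commutes with all the conjugates of some $U\in\mathcal K$ commutes with $\bar G$, hence is scalar. No element of $\mathcal K$ is scalar. So the bracket in a) is not identically zero in $\sigma_1$, and a) follows by compactness of $\mathcal K$. In b), each $\sigma_j$ can be chosen so as to lower the dimension of the common commutant, until only scalars remain. For $r\ge d^2$, the Gram determinant of the map $E\mapsto([E,\sigma_j^{-1}U_j\sigma_j])_j$ on matrices of trace zero is therefore not identically zero, and we conclude in the same way. In c), each term has Fourier transform at most $\min(1,C(\zeta\|y\|)^{-c})$ at $y\in\g$. For $r$ large, the product has integral at most $C\zeta^{-d}$.
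\end{proof}

The last lemma combines the multiplicity argument of \cite{SX} with the extraction of small sets from a heat kernel, as in \cite{ABS}. We write $\mu=\mu_{X(0)}$.

\begin{lem}\label{thin}
Let $\pi$ be irreducible of large dimension $N$, with $\|\pi(\mu)\|\ge1-\varepsilon$, $\varepsilon<1/8$. Put $\delta=N^{-2}$. There is a set $F\subset G$ of positive measure, covered by $CN^{-1/4}\delta^{-d}$ balls of radius $2\delta$, such that $m(wF\setminus F)=O(\ell\sqrt\varepsilon)\,m(F)$ for every word $w$ of length $\ell$.
\end{lem}
\begin{proof}
Let $\varphi$ be the normalized indicator of the ball $B(e,\delta)$, for a bi-invariant metric. As $\pi$ is $CN$-Lipschitz, $\pi(\varphi)$ is a scalar of modulus at least $1/2$. Plancherel's formula gives $\|\mu^j*\varphi\|_2^2\ge N(1-\varepsilon)^{2j}/4\ge N^{1/2}/4$ for $j\le(\log N)/(8\varepsilon)$, whereas $\|\varphi\|_2^2\le CN^{2d}$. For one of these $j$, the function $\psi=\mu^j*\varphi$ therefore satisfies
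$$\langle P\psi,\psi\rangle\ge\|P\psi\|_2^2\ge(1-C\varepsilon)\|\psi\|_2^2.$$
By Cauchy--Schwarz, $\sum_i\|\psi^2(X_i\,\cdot)-\psi^2\|_1=O(\sqrt\varepsilon)\|\psi\|_2^2$. Moreover $\int\min(\psi^2,N^{1/2})\,dm\le N^{1/4}\le\|\psi\|_2^2/2$. Integrating over the levels $\lambda\ge N^{1/2}$, we find a set $F=\{\psi^2>\lambda\}$ of positive measure with $\sum_im(X_iF\triangle F)=O(\sqrt\varepsilon)\,m(F)$. Each $x\in F$ satisfies $\mu^j(B(x,\delta))\ge cN^{1/4}\delta^d$, which bounds the size of a $2\delta$-separated subset of $F$.
\end{proof}

\section{Random words carried by a set}\label{s2}

In this section $F\subset G$ has positive measure, $m_F$ is the normalized restriction of $m$ to $F$, and $n$ is a positive integer.

\begin{defns}
A {\it random word} consists of a finite probability space $(\Omega,\nu)$ of {\it labels}, a word $w_\omega$ for each label, and a subset of labels which are called {\it good}. Its length is the maximal length of the $w_\omega$. The {\it good mass} of an event is the measure of the set of its good labels.

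It is {\it carried by $F$ with cost $\kappa$ and defect $\eta$} if there is a measurable function $f\ge0$ on $G\times\Omega$, vanishing unless $\omega$ is good, $x\in F$ and $w_\omega x\in F$, such that
$$\sum_\omega f(x,\omega)\le1,\qquad\sum_\omega f(w_\omega^{-1}x,\omega)\le1,\qquad f(x,\omega)\le e^\kappa\nu(\omega),$$
and $\int\sum_\omega f(x,\omega)\,dm_F(x)\ge1-\eta$.

Let $g$ be a random word and $z$ a function of its label. The {\it reflection of $g$ over $z$} is the random word $g_{\omega'}^{-1}g_\omega$, where $\omega,\omega'$ are conditionally independent copies of the label given $z$. The pair is good when both labels are.
\end{defns}

Part c) of the next lemma is what allows us to form commutators. The use of conditionally independent copies is borrowed from the entropy proofs of inequalities of Sidorenko type (see for instance \cite{CL}).

\begin{lem}\label{ops}
Let $\gamma$ and $g$ be carried by $F$, with costs $\kappa_1,\kappa_2$ and defects $\eta_1,\eta_2$.

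a) If a set of good mass $\beta$ is removed from the good labels of $\gamma$, its defect increases by at most $e^{\kappa_1}\beta$.

b) The product $g\gamma$, with independent labels, is carried with cost $\kappa_1+\kappa_2$ and defect $\eta_1+\eta_2$.

c) Let $u$ be a reflection of $g$, independent of $\gamma$. Then $\gamma u\gamma^{-1}$ is carried with cost $2\kappa_1+2\kappa_2+n$ and defect $\eta_1+\eta_2+e^{-n}$. If $g$ is selected, according to the label of $\gamma$, among $q$ random words with this cost and defect, the same holds with $q\eta_2$ in place of $\eta_2$.
\end{lem}
\begin{proof}
Let $f_1,f_2$ be the functions attached to $\gamma,g$, and denote the label of $\gamma$ by $\alpha$. Assertion a) is clear. For b), take $f_1(x,\alpha)f_2(\gamma_\alpha x,\omega)$ and use $ab\ge a+b-1$ on $[0,1]^2$.

For c), let $\nu$ be the joint law of $(\alpha,\omega)$ and set
$$\phi(y,\alpha,\omega)=f_1(g_\omega^{-1}y,\alpha)f_2(g_\omega^{-1}y,\omega),\qquad Z(y,\alpha,z)=\sum_{z(\omega)=z}\phi(y,\alpha,\omega).$$
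The total mass of $\phi$ is at least $1-\eta_1-q\eta_2$. Replace $\phi$ by $0$ wherever $Z<e^{-n}\nu(\alpha,z)$. This removes a mass at most $e^{-n}$. For $z(\omega)=z(\omega')=z$, define
$$f(\gamma_\alpha g_\omega^{-1}y;\alpha,\omega,\omega')=\frac{\phi(y,\alpha,\omega)\,\phi(y,\alpha,\omega')}{Z(y,\alpha,z)},$$
with $0/0=0$. The word $\gamma u\gamma^{-1}$ sends $\gamma_\alpha g_\omega^{-1}y$ to $\gamma_\alpha g_{\omega'}^{-1}y$, and both points are in $F$ when $f>0$. Summing over $\omega'$ and then over $\omega$, we get $\sum_{\omega,\omega'}f(x;\alpha,\omega,\omega')\le f_1(\gamma_\alpha^{-1}x,\alpha)$. This gives the first marginal inequality; the second follows by exchanging $\omega$ and $\omega'$. The mass of $f$ is that of $\phi$. Finally $f\le e^{2\kappa_1+2\kappa_2+n}\,\nu(\alpha,\omega)\nu(\alpha,\omega')/\nu(\alpha,z)$.
\end{proof}

\begin{lem}\label{start}
Let $w^1,\dots,w^q$ be random words all of whose labels are good, with $m(w^j_\omega F\setminus F)\le m(F)/(2q)$ for all $j,\omega$. Let $\tilde w^j$ be a product of $10qn$ independent factors, each of which is omitted with probability $1/2$ and is otherwise $(w^j_{\omega'})^{-1}w^j_\omega$, with $\omega,\omega'$ independent. Declare its label good unless all the factors are omitted. Then there is $F'\subset F$ which carries every $\tilde w^j$ with cost $10qn$ and defect $e^{-n}$.
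\end{lem}
\begin{proof}
Let $T_j$ be the average of the translation operators by $w^j$. Put $F_0=F$ and
$$F_{i+1}=\{x\in F_i:T_j^*T_j1_{F_i}(x)\ge1/(10q)\text{ for all }j\},\qquad F'=\bigcap_iF_i.$$
Suppose that $m(F')=0$. For some $j$, the set $E$ of points removed on account of $T_j$ has $m(E)\ge m(F)/q$. Ordering pairs of points of $E$ by their time of removal, we get $\|T_j1_E\|_2^2\le m(E)/(5q)$. But $\langle T_j1_E,1_F\rangle\ge m(E)-m(F)/(2q)\ge m(E)/2$. Cauchy--Schwarz yields $m(E)\le4m(F)/(5q)$, a contradiction.

Thus $m(F')>0$, and $T_j^*T_j1_{F'}\ge1/(10q)$ on $F'$. Consider the chain on $F'$ which draws $(w^j_{\omega'})^{-1}w^j_\omega$, applies it if the image is in $F'$, and omits it otherwise. It preserves $m_{F'}$, by symmetry. The law of one step is at most twice the law of one factor. The probability of $10qn$ consecutive omissions is at most $e^{-n}$.
\end{proof}

\section{Construction of equidistributed words}\label{s3}

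\subsection{Jets and initial families}

Let $J$ be an integer, large in terms of all the data, and put
$$S=J^{100},\qquad n=\lceil(\log J)^4\rceil.$$
The {\it jet} of a word is its Taylor series at $0$ modulo terms of degree greater than $S$. On such truncated matrix series we use the submultiplicative norms
$$|A|_p=\sum_{|\alpha|\le S}\|A_\alpha\|e^{-p|\alpha|}\quad(p\ge n),\qquad|A|=|A|_n.$$
All our words will have length less than $e^{n/2}$. A letter satisfies $|w-\bar w|_p=O(e^{-p})$, so that
\begin{equation}\label{norms}
|w-\bar w|_p\le e^{-p/3},\qquad|w|_p\le2,\qquad e^{-pS}|A|\le|A|_p\le|A|.
\end{equation}

We will build two sequences of random words, $A_i$ for $i\ge0$ and $B_i$ for $i\ge2$. We give $A_i$ the {\it rank} $i+381$ and $B_i$ the rank $i+b$, where $b=b(G)\ge400$ is an integer fixed below. We say that they are {\it $K$-admissible} if their length is at most $KJ^{\rm rank}$ and:

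\smallskip
$(A_i)$ \ every set of jets of $|\cdot|$-diameter at most $\exp(-KJ^{i+102})$ has good mass at most $\exp(-J^{i+299}/K)$;

$(B_i)$ \ every ball of $\bar G$ of radius $\exp(-J^i)$ has good mass at most $\exp(-(d-KJ^{-2})J^i)$.
\smallskip

These conditions weaken as $K$ grows. We always assume $1\le K\le\sqrt J$.

By Lemma \ref{sk}, for $Q\ge1$ there are $ce^{dQ}$ words of length $O(Q^C)$ whose values are $3e^{-Q}$-separated. The uniform law on them provides $C$-admissible words $B_i$ for $2\le i\le104$, once $b$ is large enough. This fixes $b$. The next lemma, with $s=\lfloor J^{20}/2\rfloor$, provides $A_0$.

\begin{lem}\label{base}
For each integer $1\le s\le J^{20}/2$ there are $2^{s^{15}}$ words of length at most $s^{19}n^C$ whose jets are at mutual distance greater than $e^{-JS}$.
\end{lem}
\begin{proof}
Put $\varrho=e^{-n}$ and $\tau=(\varrho,t_1,t_2)$, so that $|\tau^\alpha|=\varrho^{|\alpha|}$ for $\alpha\in\mathbb N^3$, $|\alpha|\le S$. Choose $e_1,e_2,e_3\in\g$, non zero, with $[e_1,e_2]=e_3$ and cyclically. For $1\le|\alpha|\le S$ and $a=1,2,3$ there is a word $u_{\alpha,a}$ of length at most $|\alpha|^2n^C$ with
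$$|u_{\alpha,a}-1-\tau^\alpha e_a|\le\varrho^{|\alpha|+1/2}.$$
Indeed, for $|\alpha|=1$, Lemma \ref{sk} with $\zeta=\varrho^2$ gives a relative error at most $n^C\varrho$, since the terms of degree at least $2$ of a word of length $\ell\le n^C$ have norm $O(\ell^2\varrho^2)$. For general $\alpha$, take commutators along a balanced binary tree. As $uvu^{-1}v^{-1}-1=[u-1,v-1]u^{-1}v^{-1}$, each level multiplies the length by $4$ and the relative error by $C$.

Let $\alpha$ range over $\{1,\dots,s^2\}^3$ and $\beta$ over $s^2\{1,\dots,s^3\}^3$. The $s^{15}$ sums $\alpha+\beta$ are distinct and have degree at most $6s^5\le S$. For $\epsilon_{\alpha\beta}\in\{0,1\}$, put
$$w_\epsilon=\prod_\beta\gamma_\beta\,u_{\beta,2}\,\gamma_\beta^{-1},\qquad\gamma_\beta=\prod_\alpha u_{\alpha,1}^{\epsilon_{\alpha\beta}},$$
in a fixed order. The length is as stated. We use the identity
\begin{equation}\label{ident}
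\gamma u\gamma^{-1}-\gamma'u\gamma'^{-1}=\gamma'\,[\gamma'^{-1}\gamma,u-1]\,\gamma^{-1}.
\end{equation}
All partial products are within $J^C\varrho$ of $1$. Hence changing one digit $\epsilon_{\alpha\beta}$ changes $w_\epsilon$ by $\pm\tau^{\alpha+\beta}e_3$, up to an error of norm at most $\varrho^{|\alpha+\beta|+1/3}$. Pass from $\epsilon$ to $\epsilon'\ne\epsilon$ one digit at a time, and let $j$ be the least degree which occurs. Distinct monomials in $\tau$ of degree $j$ involve distinct powers of $(t_1,t_2)$, so they do not cancel. The other terms add up to at most $J^C\varrho^{j+1/3}$. Thus $|w_\epsilon-w_{\epsilon'}|\ge c\varrho^j>e^{-JS}$.
\end{proof}

To each $\ell=J^j$, $j\ge1$, we attach two random words of length at most $\ell$, assuming that the $A_i$ and $B_i$ of rank less than $j$ have been built.

The {\it seed} gives good mass at most $e^{-h}$ to every set of jets of diameter at most $e^{-S\ell}$, where
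$$h=\max(J^{1/2},\ell J^{-84}).$$
For $j\ge382$ it is $A_{j-382}$. For $j\le381$ it is the uniform law on the words of Lemma \ref{base}, with $s$ as large as the length permits; then $s^{19}\ge c\max(Jn^{-C},\ell/J)$ and $s^4\le J^{80}$, which gives the bound.

The {\it mixer} gives good mass at most $Ce^{-(d-1/J)\theta}$ to every ball of $\bar G$ of radius $e^{-\theta}$. For $j\ge b+3$ it is $B_{j-b-1}$, with $\theta=\ell J^{-b-1}$. Otherwise it comes from Lemma \ref{sk}, with $\theta=n^2$. In all cases
$$n^2\le\theta\le\min(h,\ell J^{-1/2}).$$
Smoothed at scale $e^{-\theta}$, the good part of a mixer has density at most $Ce^{\theta/J}$. Consequently, if the $\sigma_j$ in Lemma \ref{haar} a), b) are independent mixers and $\zeta=e^{-\theta}$, the exceptional events have good mass at most $e^{-c\theta}$.

\subsection{Words of prescribed depth}

Define the {\it depth} of a word by $\dep(u)=-\log(2\|\bar u-1\|)$. For $\ell=J^j$ put $p=(C_*+3)\ell$.

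\begin{prop}\label{deep}
Let $1\le D\le J^{104}\ell$. There is a random word $u$ of length at most $J^{377}\ell$, which is a reflection of a product $g\sigma$, and has the form $\sigma^{-1}v\sigma$ with $\sigma$ a mixer independent of $v$. Outside a set of good mass at most $e^{-c\theta}$, its good labels satisfy
\begin{equation}\label{reg}
D\le\dep(u)\le D+JS\ell,\qquad|u-\bar u|_p\le e^{-\ell/2}\|\bar u-1\|.
\end{equation}
Moreover:

1) If all the labels of the seed and the mixer are good, the label of $u$ is good with probability at least $1-e^{-n}$.

2) If the seed and the mixer are carried by a set with cost $\kappa\in[n,\theta J^{-400}]$ and defect $\eta\ge e^{-n}$, then $g\sigma$ is carried by it with cost $J^{377}\kappa$ and defect $e^{C(\log J)^2}\eta$.
\end{prop}
\begin{proof}
a) {\it The seed.} Put $D_0=h/(8d)$ and $D_1=(C_*+2)S\ell$. By Lemma \ref{dio} and \eqref{norms}, two words of length at most $\ell$ whose values are within $2e^{-D_1}$ have jets within $e^{-S\ell}$. So the seed gives good mass at most $e^{-h}$ to each ball of $\bar G$ of radius $e^{-D_1}$.

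Partition $\bar G$ into at most $Ce^{h/8}$ cells of diameter at most $e^{-D_0}/2$. Let $g_1$ be the seed, where we cease to call good the labels whose cell has probability less than $e^{-h/2}$. Their total probability is at most $e^{-h/4}$. Let $z$ be the cell, and put $D(z)=D_0$.

\smallskip
b) {\it The recursion.} For $q\ge1$ we construct a random word $g_q$, a function $z$ of its label, and a number $D(z)\ge qD_0$. We let $u_q$ be the reflection of $g_q\sigma$, where $\sigma$ is an independent mixer, over the pair formed by $z$ and the label of $\sigma$. Certain good labels of $u_q$ will be called {\it regular} in c).

For $q\ge2$, draw $g=g_{\lceil q/2\rceil}$, with its function $z$. Then draw a new word $u=u_{q'}$, where
$$q'=\max\big(1,\lceil q-D(z)/D_0\rceil\big)\le\lceil q/2\rceil.$$
Put $g_q=gug^{-1}$. Its label is good if that of $g$ is good and that of $u$ is regular. Its function $z^+$ consists of $z$ and the label of $u$. Put $D(z^+)=D(z)+\dep(u)$ if $u$ is regular, and $D(z^+)=qD_0$ otherwise.

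The recursion has $\lambda_q=\lceil\log_2q\rceil$ levels, so $u_q$ has length at most $Cq^2\ell$. We stop at $q=\lceil D/D_0\rceil\le CJ^{188}$.

\smallskip
c) {\it Regular labels.} The word $g_q$ is obtained from a seed by successive operations $g\mapsto gu^{(i)}g^{-1}$, $1\le i\le\lambda_q$, and $z$ records the cell and all the $u^{(i)}$. The two copies $g,g'$ in a reflection thus come from two seeds drawn independently in one cell. Let $v_i$ be the quotient $g'^{-1}g$ after $i$ operations. If $g'$ denotes the second copy before the $i$-th operation, then
\begin{equation}\label{comm}
v_i-1=g'(u^{(i)})^{-1}\,[v_{i-1}-1,u^{(i)}-1]\,v_{i-1}^{-1}g'^{-1}.
\end{equation}
A good label of $u_q$ is regular if $\|\bar v_0-1\|\ge e^{-D_1}$ and, for every $i$,
$$\|[\bar v_{i-1}-1,\bar u^{(i)}-1]\|\ge e^{-\theta}\|\bar v_{i-1}-1\|\,\|\bar u^{(i)}-1\|.$$
By a), the first condition fails on a good mass at most $e^{-h/2}$. The outer mixer of $u^{(i)}$ is independent of $v_{i-1}$ and of the rest of the label of $u^{(i)}$. By Lemma \ref{haar} a), the first failure occurs at step $i$ on a good mass at most $e^{-c\theta}$. After decreasing $c$, the non regular labels have good mass at most $e^{-c\theta}$.

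\smallskip
d) {\it Proof of \eqref{reg}.} Consider a regular label and put $W=D_1+\ell$. We have $D_0\le\dep(v_0)\le D_1$, and \eqref{comm} gives
$$0\le\dep(v_i)-\dep(v_{i-1})-\dep(u^{(i)})\le\theta+1.$$
Hence $D(z)\le\dep(u_q)\le D(z)+W$. By induction and the choice of $q'$,
$$qD_0\le D(z)\le qD_0+3\lambda_qW.$$
This proves the first part of \eqref{reg}.

For the second, let $\zeta(v)=|v-\bar v|_p/\|\bar v-1\|$. Lemma \ref{dio} gives $\zeta(v_0)\le e^{-\ell}$. As long as these quantities are at most $1$, \eqref{norms} and \eqref{comm} give
$$\zeta(v_i)\le Ce^\theta\big(\zeta(v_{i-1})+\zeta(u^{(i)})+e^{-\ell}\big),\qquad\zeta(\sigma^{-1}v\sigma)\le C(\zeta(v)+e^{-\ell}).$$
By induction $\zeta(u_q)\le(Ce^\theta)^{\lambda_q+1}e^{-\ell}\le e^{-\ell/2}$.

\smallskip
e) {\it Proof of 1) and 2).} A label involves at most $J^C$ of the conditions in a) and c). Each is the first to fail with probability at most $e^{-c\theta}$, and $\theta\ge n^2$. This gives 1).

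For 2), apply Lemma \ref{ops} b), c) along the recursion. The cost of $g_q\sigma$ is at most $Cq^2\kappa\le J^{377}\kappa\le\theta/J$. By Lemma \ref{ops} a), each removal of labels therefore adds at most $e^{-n}$ to the defect. Each of the $\lambda_q\le C\log J$ levels multiplies the bound on the defect by at most $Cq$.
\end{proof}

\subsection{Change of scale}

In the two constructions below, a label is declared good when the labels of all its constituents are good, all the words taken from Proposition \ref{deep} are regular, and any further condition stated is satisfied.

\begin{prop}\label{stepA}
From a $K$-admissible $A_i$, and the seed and mixer attached to $\ell=J^{i+1}$, one obtains a $CK$-admissible $A_{i+1}$.
\end{prop}
\begin{proof}
Put $L=KJ^{i+102}$ and $H=J^{i+299}/K$. Then $pS\le JS\ell\le L$. Let $u$ be given by Proposition \ref{deep}. For a regular label, set
$$\Phi_u(\gamma)=\gamma(u-1)\gamma^{-1}/\|\bar u-1\|.$$
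A good label $\gamma$ of $A_i$ is {\it heavy} for $u$ if the set of $\gamma'$ with $|\Phi_u(\gamma')-\Phi_u(\gamma)|_p\le e^{-3L}$ has good mass greater than $e^{-H/(2r)}$.

\smallskip
a) We show that heavy pairs $(\gamma,u)$ have probability at most $e^{-c\theta}$. Take independent copies $u_1,\dots,u_r$ of $u$, and put $U_j=(\bar u_j-1)/\|\bar u_j-1\|$. By Lemma \ref{haar} b), outside a set of probability $e^{-c\theta}$, regular labels satisfy
$$\sum_j\|[E,U_j]\|\ge e^{-\theta}\|E\|\quad\text{for all $E$ of trace zero.}$$
Fix such labels, and suppose that $|\Phi_{u_j}(\gamma)-\Phi_{u_j}(\gamma')|_p\le4e^{-3L}$ for all $j$. Write the jet of $\gamma'^{-1}\gamma$ as $s+E$, with $s$ scalar and $E$ of trace zero. Apply the last inequality to each coefficient of $E$. With \eqref{ident} and \eqref{reg}, we get
$$e^{-\theta}|E|_p\le Ce^{-3L}+Ce^{-\ell/2}|E|_p,\quad\text{hence}\quad|E|_p\le Ce^{\theta-3L}.$$
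Orthogonality gives $|s^2-1|_p\le C|E|_p$. As $-1\notin\bar G$, the constant term of $s$ is close to $1$, and by \eqref{norms} $s+1$ has a bounded inverse. Thus $|\gamma-\gamma'|_p\le Ce^{\theta-3L}$, and $|\gamma-\gamma'|\le e^{-L}$.

The images under $\Phi_{u_j}$ of the labels heavy for $u_j$ are covered by $e^{H/(2r)}$ balls of radius $2e^{-3L}$, as one sees by taking a maximal separated subset. So the labels which are heavy for all the $u_j$ fall into at most $e^{H/2}$ sets of $|\cdot|$-diameter at most $e^{-L}$. Their mass is at most $e^{-H/2}$. By H\"older's inequality, heavy pairs have probability at most $(e^{-H/2}+e^{-c\theta})^{1/r}$, which proves the claim.

\smallskip
b) For $1\le a\le J$, let $u_a$ now be given by Proposition \ref{deep} with $D=5aL$, and let $\gamma_a$ be a copy of $A_i$, all independent. Define
$$A_{i+1}=v_1v_2\cdots v_J,\qquad v_a=\gamma_au_a\gamma_a^{-1},$$
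and require of a good label that no pair $(\gamma_a,u_a)$ be heavy. As $J^{377}\ell\le J^{i+381}$, the length is at most $3KJ^{i+382}$.

Fix the $u_a$, and a set of jets of diameter at most $e^{-5(J+1)L}$. Take two good labels whose products lie in this set and which share $\gamma_1,\dots,\gamma_{a-1}$. The product $v_{a+1}\cdots v_J$ is within $Ce^{-5(a+1)L}$ of $1$ for $|\cdot|_p$. Hence $|v_a-v_a'|_p\le Ce^{-5(a+1)L}$. Since $\dep(u_a)\le(5a+1)L$,
$$|\Phi_{u_a}(\gamma_a)-\Phi_{u_a}(\gamma_a')|_p\le e^{-3L}.$$
Given $\gamma_1,\dots,\gamma_{a-1}$, the possible labels $\gamma_a$ therefore have mass at most $e^{-H/(2r)}$. The set has good mass at most $e^{-JH/(2r)}$.
\end{proof}

\begin{prop}\label{stepB}
Let $i\ge104$. From a $K$-admissible $B_i$, and the seed and mixer attached to $\ell=J^{i-103}$, one obtains a $CK$-admissible $B_{i+1}$.
\end{prop}
\begin{proof}
Put $Q=J^i$, so that $JS\ell=QJ^{-2}$. For $1\le a<J$ and $1\le j\le r$, let $u_{aj}$ be given by Proposition \ref{deep} with $D=aQ$, and let $\gamma_0,\gamma_{aj}$ be copies of $B_i$, all independent. Define
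$$B_{i+1}=\gamma_0V_1\cdots V_{J-1},\qquad V_a=\prod_{j=1}^r\gamma_{aj}u_{aj}\gamma_{aj}^{-1}.$$
The length is at most $CKJ^{i+1+b}$. Fix regular $u_{aj}$ and write $\bar u_{aj}=\exp(e^{-aQ}\xi_{aj})$, with $ce^{-Q/J^2}\le\|\xi_{aj}\|\le1$. Then
$$\|\bar V_a-1-e^{-aQ}\Sigma_a\|\le Ce^{-(a+1)Q},\qquad\Sigma_a=\sum_j\bar\gamma_{aj}\xi_{aj}\bar\gamma_{aj}^{-1}.$$
Suppose that the value of $B_{i+1}$ lies in a given ball of radius $e^{-JQ}$. Then $\bar\gamma_0$ lies in a ball of radius $Ce^{-Q}$, and each $\Sigma_a$ lies in a ball of radius $Ce^{-Q}$ determined by the preceding factors. Smoothed at scale $e^{-Q}$, the good part of $B_i$ has density at most $Ce^{KQ/J^2}$. By Lemma \ref{haar} c), each of these $J$ successive conditions has good mass at most $\exp(-dQ+CKQ/J^2)$. Their product is the required bound.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Put $M=4b$. Let $\pi$ have large dimension $N$, and take
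$$J=\big\lceil\exp(C_0\sqrt{\log\log N})\big\rceil,\qquad\varepsilon=J^{-5M},$$
where $C_0=C_0(G)$ is chosen below. We suppose that $\|\pi(\mu)\|\ge1-\varepsilon$ and derive a contradiction. This suffices, because only finitely many representations remain, and for them density gives $\|\pi(\mu)\|<1$. Let $F$ and $\delta$ be as in Lemma \ref{thin}.

In Propositions \ref{stepA} and \ref{stepB}, a word of rank $R$ is built from words of lower rank, with $\ell=J^j$ and $R-2b<j<R$. We proceed by induction on the rank.

\smallskip
a) {\it Ranks $R\le2M$.} Here we disregard $F$. If all the labels of the words already built are good, the new label is good with probability at least $1/2$, by Proposition \ref{deep} and the bound on heavy pairs. We condition on this event, which changes $K$ by a bounded factor. In this way we get $C$-admissible words of all ranks up to $2M$, with only good labels.

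They have length at most $J^{2M+1}$, and $J^{2M+1}\sqrt\varepsilon$ tends to $0$. So Lemma \ref{start} applies to the $2M$ words whose rank lies in $(M,2M]$. We replace these words by the products given by that lemma. The new words are $Cn$-admissible: condition on everything except the first copy $w_\omega$ which occurs, and use \eqref{norms}. They are carried by a set $F'\subset F$ with cost $Cn\le J$ and defect $e^{-n}$.

\smallskip
b) {\it Ranks $2M<R\le c_0\log J$.} We claim that the words of rank in $(M,R]$ are $K_R$-admissible, and are carried by $F'$ with cost $K_RJ^{{\rm rank}-M}$ and defect $\eta_R$, where
$$K_R=nC^R,\qquad\eta_R=\exp\big(CR(\log J)^2-n\big).$$
We choose $c_0=c_0(G)$ so that $K_R\le\sqrt J$ in this range. Note that $\eta_R<1/2$ and that the lengths are less than $e^{n/2}$.

Assume the claim for $R-1$ and put $K=K_{R-1}$. The seed and mixer used at rank $R$ have rank $j-1>M$. They are carried with cost $\kappa=K\ell J^{-M}$, and $\theta=\ell J^{-b-1}\ge J^{R-3b}$. So Proposition \ref{deep} 2) applies. In both constructions $J^{380}\ell\le J^{R-1}$. By Lemma \ref{ops} c), each factor $\gamma u\gamma^{-1}$ is carried with cost
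$$2KJ^{R-1-M}+2J^{377}\kappa+n\le3KJ^{R-1-M}\le\theta/J.$$
Non regular labels and heavy pairs have good mass at most $e^{-c\theta}$. Removing them from this factor adds at most $e^{-n}$ to its defect. There are at most $rJ$ factors, and Lemma \ref{ops} b) proves the claim for $R$.

\smallskip
c) {\it Conclusion.} Let $Q=J^i$ be the least power of $J$ with $Q\ge\log(1/\delta)$. Then $Q\le2J\log N$. For $C_0$ large, and then $N$ large, we have $2M<i+b\le c_0\log J$. Thus $B_i$ is $\sqrt J$-admissible, and is carried by $F'$ with cost $QJ^{-2}$ and defect less than $1/2$. There is therefore $x\in F'$ such that the event $\{w_\omega x\in F\}$ has good mass at least $e^{-Q/J^2}/2$.

On the other hand, Lemma \ref{thin} shows that $\Ad(Fx^{-1})$ is covered by $CN^{-1/4}e^{dQ}$ balls of radius $e^{-Q}$. By $(B_i)$, the same event has good mass at most $CN^{-1/4}\exp(QJ^{-3/2})$. Since $QJ^{-3/2}=o(\log N)$, the two bounds are incompatible. \qed

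\medskip{\it Remarks.} 1) The theorem holds, with another $c(t)$, for any probability measure charging $e$ and the $X_i(t)$. Indeed, for a unit vector $v$, the quantity $1-\|\pi(\mu)v\|^2$ then dominates a multiple of $\sum_i\|\pi(X_i)v-v\|^2$.

2) The second parameter serves in Lemma \ref{base}. It makes the initial family so large that the words of Proposition \ref{deep} are shorter than $A_i$.

\section{Applications to random walks}

\begin{cor}
Let $X$ satisfy the estimate of Theorem \ref{main}, and let $P$ be its Markov operator.

1) For every H\"older function $\varphi$ on $G$ and all large $j$,
$$\|P^j\varphi-m(\varphi)\|_\infty\le\exp\big(-j\,e^{-C\sqrt{\log j}}\big).$$

2) Let $\varphi\in L^2(G)$ be real with mean zero. Suppose that, for some $\alpha>0$, $\|\varphi(g\,\cdot)-\varphi\|_2=O(|\log{\rm dist}(g,e)|^{-\alpha})$ as $g\to e$. Then $\varphi=\psi-P\psi$ with $\psi\in L^2(G)$, and the sums of $\varphi$ along the stationary random walk satisfy the central limit theorem.
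\end{cor}
\begin{proof}
Let $E_T$ be the projection on the eigenspaces of the Laplacian with eigenvalue at most $T$. For large $T$, the representations occurring in its range have dimension at most $T^C$, and $\|E_T\varphi\|_\infty\le T^C\|\varphi\|_2$.

1) Smooth $\varphi$ by the heat kernel at time $T^{-1/2}$ and apply $E_T$. The uniform error is at most a negative power of $T$. For the resulting function, the quantity to be bounded is at most $T^C\exp(-je^{-C\sqrt{\log\log T}})$. Take $\log T=je^{-2C\sqrt{\log j}}$.

2) Comparison with the heat kernel at time $1/T$ gives $\|\varphi-E_T\varphi\|_2=O((\log T)^{-\alpha})$. Decompose $\varphi$ along $T=\exp(2^i)$ and invert $I-P$ on each piece. The series converges, because $\sum_i2^{-\alpha i}e^{C\sqrt i}<\infty$. The last assertion is then the theorem of Gordin and Lif\v sic \cite{GL}.
\end{proof}

Both statements pass to the homogeneous spaces of $G$, and in particular to spheres on which $G$ acts transitively.

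\section{Examples}

\subsection{Rotations about two fixed axes}
Let $\xi_1,\xi_2$ generate $\g$, and put $X(t)=(\exp t_1\xi_1,\exp t_2\xi_2)$. For almost every $t$, the closed group generated contains both one parameter subgroups, so $X(t)$ is dense. If $a_i\xi_i=v-\Ad(X_i)v$ for some $v\in\g$, then $a_i=0$, since the right side is orthogonal to $\xi_i$. The family is thus non degenerate. For $G=SO(3)$, the theorem applies to any two distinct axes and almost every pair of angles.

\subsection{Local gates}
Suppose that $G$ is generated by closed connected subgroups $G_1,\dots,G_s$, and draw two independent Haar elements in each. The tuple is almost surely dense. The family is non degenerate, as the conjugacy classes of two coordinates can be moved independently. This covers random two-qubit gates placed on the edges of a connected graph with $q\ge2$ vertices, with $G=SU(2^q)$.

\subsection{Surface groups}
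The representations in $G$, with finite centralizer, of the fundamental group of a closed orientable surface of genus $g\ge2$ form an analytic manifold, of dimension $(2g-2)d$ modulo conjugation \cite{Go}. The theorem applies almost everywhere on each component which contains a representation with dense image.

\section{Questions}

1) Can the factor $\exp(-C\sqrt{\log\log N})$ be removed? It balances two losses: a constant at each change of scale, and a power of $S$ in passing from jets to values.

2) Is Theorem \ref{main} true for families with a single parameter modulo conjugation?

3) Is there an analogous estimate for generic dense subgroups of non compact simple Lie groups, and of the motion groups considered in \cite{CG}?

\begin{thebibliography}{BG08}

\bibitem[ABS]{ABS} S. Arora, B. Barak, D. Steurer, Subexponential algorithms for unique games and related problems, J. ACM 62 (2015).

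\bibitem[BS]{BS} Y. Benoist, N. de Saxc\'e, A spectral gap theorem in simple Lie groups, Invent. Math. 205 (2016).

\bibitem[BG08]{BG08} J. Bourgain, A. Gamburd, On the spectral gap for finitely-generated subgroups of $SU(2)$, Invent. Math. 171 (2008).

\bibitem[BG12]{BG12} J. Bourgain, A. Gamburd, A spectral gap theorem in $SU(d)$, J. Eur. Math. Soc. 14 (2012).

\bibitem[CL]{CL} D. Conlon, J. Lee, Finite reflection groups and graph norms, Adv. Math. 315 (2017).

\bibitem[CG]{CG} J.-P. Conze, Y. Guivarc'h, Ergodicity of group actions and spectral gap, applications to random walks and Markov shifts, Discrete Contin. Dyn. Syst. 33 (2013).

\bibitem[DN]{DN} C. Dawson, M. Nielsen, The Solovay--Kitaev algorithm, Quantum Inf. Comput. 6 (2006).

\bibitem[Do]{Do} D. Dolgopyat, On mixing properties of compact group extensions of hyperbolic systems, Israel J. Math. 130 (2002).

\bibitem[Fi]{Fi} D. Fisher, ${\rm Out}(F_n)$ and the spectral gap conjecture, Int. Math. Res. Not. (2006).

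\bibitem[GJS]{GJS} A. Gamburd, D. Jakobson, P. Sarnak, Spectra of elements in the group ring of $SU(2)$, J. Eur. Math. Soc. 1 (1999).

\bibitem[Go]{Go} W. Goldman, The symplectic nature of fundamental groups of surfaces, Adv. Math. 54 (1984).

\bibitem[GL]{GL} M. Gordin, B. Lif\v sic, The central limit theorem for stationary Markov processes, Soviet Math. Dokl. 19 (1978).

\bibitem[KR]{KR} V. Kaloshin, I. Rodnianski, Diophantine properties of elements of $SO(3)$, Geom. Funct. Anal. 11 (2001).

\bibitem[Ku]{Ku} G. Kuperberg, How hard is it to approximate the Jones polynomial?, Theory Comput. 11 (2015).

\bibitem[PS]{PS} O. Pikhurko, K. Sakamoto, A zero-one law for the spectral gap property of pairs in $SU(2)$, arXiv:2603.17869.

\bibitem[Ra]{Ra} M. S. Raghunathan, Discrete subgroups of Lie groups, Springer, 1972.

\bibitem[SX]{SX} P. Sarnak, X. Xue, Bounds for multiplicities of automorphic representations, Duke Math. J. 64 (1991).

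\bibitem[St]{St} E. M. Stein, Harmonic analysis, Princeton University Press, 1993.

\bibitem[Va]{Va} P. Varj\'u, Random walks in compact groups, Doc. Math. 18 (2013).

\end{thebibliography}

\end{document}
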